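\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\ind}{\mathds{1}}
\newcommand{\les}{\lesssim}
\newcommand{\sm}{\setminus}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\sign}{sign}
\allowdisplaybreaks

\begin{document}

\title[Many-body unique continuation]{On many-body unique continuation with form-bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B60, 35J10, 81V70}
\keywords{Unique continuation, Gagliardo-Nirenberg Inequality, Hohenberg-Kohn Theorem}

\begin{abstract}
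Lewin, Lieb and Seiringer conjectured that eigenfunctions of many-body Schr\"odinger operators with infinitesimally form-bounded potentials cannot vanish on sets of positive measure. We prove this in dimensions one and two. In dimension three we prove it for all such external potentials, under a weak summability condition on the interaction.
\end{abstract}

\maketitle

\section{Introduction}

The Hohenberg-Kohn Theorem of density functional theory \cite{HK,Lieb} rests on a unique continuation property of the operator
\begin{equation}\label{eq:H}
  H(v,w)=-\Delta+\sum_{i=1}^N v(x_i)+\sum_{1\le i<j\le N}w(x_i-x_j)\qquad (x_i\in\R^d).
\end{equation}
One needs to know that its eigenfunctions do not vanish on sets of positive measure. Lewin, Lieb and Seiringer \cite{LLS} conjectured that this holds for all $N$ as soon as the potentials are infinitesimally form-bounded. We use the local version of this hypothesis: for every ball $B\subset\R^d$ and every $\eps>0$ there is $C_{B,\eps}$ such that
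\begin{equation}\label{eq:form}
  \int_B(|v|+|w|)|\varphi|^2\,dy\le\eps\|\nabla\varphi\|_2^2+C_{B,\eps}\|\varphi\|_2^2\qquad(\varphi\in H^1(\R^d)).
\end{equation}
They single out the treatment of more singular external potentials $v$ as an important problem. A closely related conjecture was made by Garrigue \cite{Gar1}, following Simon \cite[Section~C.9]{Simon}.

The best result for general $N$ that we know of in the literature is due to Garrigue \cite{Gar1,Gar2}. He assumes local form bounds for $|v|^2,|w|^2$ with respect to $(-\Delta)^{3/2-\delta}$, which covers $v,w\in L^p_{loc}(\R^d)$ with $p>\max\{2,2d/3\}$. His method was recently carried over to the Pauli-Fierz Hamiltonian \cite{Csirik}. Continuation from open sets had been obtained by Georgescu \cite{Geo} and Schechter, Simon \cite{SchSim}, and ground states of spinless fermions on an interval are treated in \cite{Corso}. Much more is known for one particle. Jerison and Kenig \cite{JK} reached $L^{d/2}_{loc}$ for $d\ge3$, and in $\R^3$ the Kato class and the form-bounded class are covered by Sawyer \cite{Sawyer} and by Kinzebulatov, Shartser \cite{KS}. These theorems do not give $N$-independent conditions when applied in $\R^{dN}$.

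\medskip

In this paper we attack the conjecture with weighted resolvent and Carleman estimates. We write $s_1(T)\ge s_2(T)\ge\ldots$ for the singular values of a compact operator $T$.

\begin{thm}\label{thm:3D}
Assume $d=3$, $N\in\N$ and \eqref{eq:form}. Assume moreover that
\begin{equation}\label{eq:Mac}
  \sum_{j=1}^\infty\frac1j\,s_j\big(\ind_B|w|^{1/2}(-\Delta)^{-1/2}\big)<\infty\quad\text{for all balls }B\subset\R^3.
\end{equation}
Let $\Omega\subset\R^{dN}$ be open and connected and let $\Psi\in H^1_{loc}(\Omega)$ solve $H(v,w)\Psi=E\Psi$ in $\Omega$. If $\Psi$ vanishes on a set of positive measure, then $\Psi=0$.
\end{thm}

So nothing beyond \eqref{eq:form} is required of $v$. As to $w$, \eqref{eq:form} already implies that the singular values in \eqref{eq:Mac} tend to zero, and \eqref{eq:Mac} asks for slightly more than a logarithmic rate. The Coulomb interaction satisfies it. In lower dimensions the conjecture holds as stated.

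\begin{thm}\label{thm:2D}
Assume $d\in\{1,2\}$, $N\in\N$ and \eqref{eq:form}. Then the conclusion of Theorem~\ref{thm:3D} holds.
\end{thm}

The corresponding Hohenberg-Kohn Theorem is Corollary~\ref{cor:HK}. Both theorems are deduced from Theorem~\ref{thm:general}, which deals with the inequality $|\Delta u|\le V|u|$ in a domain $\Omega\subset\R^n$. There we require that for all $x_0\in\Omega$ and $\eps>0$ there is a ball $B\subset\Omega$ centered at $x_0$ such that $W:=\ind_BV^{1/2}$ has the following properties:
\begin{itemize}
\item[(A1)] $\|W\varphi\|_2^2\le\eps\|\varphi\|_{H^1}^2$ for all $\varphi\in H^1(\R^n)$.
\item[(A2)] $\|W(-\Delta-z)^{-1}W\|_{2\to2}\le\eps$ for all $z\in\C$ with $|\Imag z|\ge1$.
\end{itemize}

\begin{rem}~
\begin{itemize}
\item[(a)] Let $\mathcal N(t)$ be the number of negative eigenvalues of $-\Delta-t\ind_B|w|$ in $L^2(\R^3)$. By the Birman-Schwinger principle, \eqref{eq:form} for $w$ means $\mathcal N(t)<\infty$ for all $t$ and $B$, whereas \eqref{eq:Mac} means $\int_1^\infty t^{-3/2}\log(1+\mathcal N(t))\,dt<\infty$.
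\item[(b)] If $w$ is locally in the Rollnik class, then $s_j\les j^{-1/4}$ and \eqref{eq:Mac} holds. In general the min-max principle gives $s_j^2\les\eps+C_{B,\eps}j^{-1/2}$. Hence \eqref{eq:Mac} also holds if $w$ satisfies \eqref{eq:form} with $C_{B,\eps}\les\exp(\eps^{-\theta})$ for some $\theta<\frac12$.
\item[(c)] No integrability beyond $L^1_{loc}$ is needed. For $g\in L^1(\R)$ and unit vectors $\omega_j$, the function $\sum_j2^{-j}g(y\cdot\omega_j-t_j)$ is admissible both as $v$ and as $w$. It can be chosen so that it lies in $L^p(B)$ for no $p>1$ and no ball $B$.
\item[(d)] We do not settle the conjecture for $d=3$ when $w$ violates \eqref{eq:Mac}, and we make no claim about it for $d\ge4$.
\end{itemize}
\end{rem}

We now describe the method. Lemma~\ref{lem:GN} is a weighted analogue of the inequality
\[
  \|u\|_q\les\|(-\Delta-1)u\|_2^{1/2}\|u\|_2^{1/2}\qquad\Big(\frac1{n+1}\le\frac12-\frac1q\le\frac1n,\ q<\infty\Big)
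\]
from \cite{FJMM,Mandel}. The idea of \cite{Mandel} is to treat large and critical frequencies separately, to decompose the latter dyadically according to the distance to the characteristic set, and to sum the resulting bounds. For $d\le2$ we use such a decomposition, with $\|Wu\|_2$ in place of $\|u\|_q$. The dyadic sum loses a logarithm, which the form bound absorbs, and (A2) follows. For $d=3$ the loss cannot be absorbed, and there are no neighbouring exponents to interpolate with. Here we use a dyadic decomposition in physical space, as Christ and Kiselev do in \cite{CK}, and sum with the aid of \eqref{eq:Mac}. This condition defines the Macaev ideal, which is familiar from the theory of triangular truncation \cite{GK}. A Poisson average over translations in frequency then turns (A2) into a Carleman estimate with linear weight, and the weighted Gagliardo-Nirenberg inequality allows us to pass to singular convex weights.

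Resolvent estimates have been used for unique continuation before, notably by Kenig, Ruiz, Sogge \cite{KRS} in $L^p$ and by Seo \cite{Seo} in weighted $L^2$ for the time-dependent equation. The patching of local parametrices goes back at least to Koch, Tataru \cite{KT}. The successive use of two Carleman weights follows H\"ormander \cite{Hor83} and Regbaoui \cite{Reg}.

\section{Preliminaries}

We write $\|\cdot\|$ for the operator norm on $L^2$, $B_r$ for the ball of radius $r$ about the origin, and $R(z):=(-\Delta-z)^{-1}$ with symbol $r_z(\xi)=(|\xi|^2-z)^{-1}$. A \emph{weight} is a function $W\ge0$ such that multiplication by $W$ maps $H^1$ boundedly to $L^2$, and thus $L^2$ to $H^{-1}$. For weights $W,W'$ and $|m(\xi)|\les\langle\xi\rangle^{-2}$ the operator $W'm(D)W$ is then bounded on $L^2$. An \emph{$\eps$-weight} is a weight satisfying (A1),(A2). We often use
\begin{equation}\label{eq:CS}
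  |\langle m(D)F,G\rangle|^2\le\int M|\hat F|^2\,d\xi\cdot\int M|\hat G|^2\,d\xi\qquad\text{if }|m|\le M.
\end{equation}
Our Gagliardo-Nirenberg inequality, in additive form, reads as follows.

\begin{lem}\label{lem:GN}
Let $W$ be an $\eps$-weight, $E\in\R$ and $\kappa\ge1$. Then
\[
  \|Wu\|_2^2\le\eps\big(\kappa^{-1}\|(-\Delta-E)u\|_2^2+\kappa\|u\|_2^2\big)\qquad(u\in H^2(\R^n)).
\]
\end{lem}
\begin{proof}
For $z=E+i\kappa$ we have $\kappa|r_z|^2=\Imag r_z$, so (A2) gives $\|WR(z)\|^2\le\eps/\kappa$. Apply this to $(-\Delta-z)u$.
\end{proof}

For a function $U\ge0$ on $\R^d$ we put
\[
  T_U:=U(1-\Delta)^{-1/2}\ \text{ if }d\le2,\qquad T_U:=U(-\Delta)^{-1/2}\ \text{ if }d=3,
\]
as well as $[U]:=\|T_U\|$ and $[U]_*:=\sum_{j\ge0}s_{2^j}(T_U)$. Since singular values decrease, $[U]_*$ is comparable to $\sum_js_j(T_U)/j$.

\begin{lem}\label{lem:small}
Assume $d\le3$ and \eqref{eq:form}. Let $y_0\in\R^d$, and let $U_\rho$ be the product of $\ind_{B_\rho(y_0)}$ with $|v|^{1/2}$ or with $|w|^{1/2}$. Then $[U_\rho]\to0$ as $\rho\to0$. In the second case we also have $[U_\rho]_*\to0$ provided that $d=3$ and \eqref{eq:Mac} holds.
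\end{lem}
\begin{proof}
Let $(\varphi_j)$ tend weakly to zero in $H^1(\R^d)$, or in $\dot H^1(\R^3)$ if $d=3$. Choose $\chi\in C_0^\infty$ with $\chi=1$ on $B_1(y_0)$. Then $(\chi\varphi_j)$ is bounded in $H^1$ and tends to zero in $L^2$, so \eqref{eq:form} gives $\|U_1\varphi_j\|_2\to0$. Thus $T_{U_1}$ is compact. Since $\ind_{B_\rho(y_0)}\to0$ strongly, we get $[U_\rho]\to0$. The last claim follows by dominated convergence from $s_j(T_{U_\rho})\le\min\{[U_\rho],s_j(T_{U_1})\}$.
\end{proof}

For a unit vector $\theta\in\R^N$ we define a function on $\R^{dN}$ by
\[
  U^\theta(x):=U(\theta\cdot x),\qquad\theta\cdot x:=\theta_1x_1+\ldots+\theta_Nx_N\in\R^d.
\]
We complete $y=\theta\cdot x$ to orthogonal coordinates $(y,x')$ and denote the dual variables by $(\eta,\xi')$, so that $\eta=\theta\cdot\xi$. The function $U^\theta$ commutes with the Fourier transform in $x'$, and it satisfies $\|U^\theta\varphi\|_2\le[U]\|\varphi\|_{H^1}$.

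\section{Resolvent analysis in dimensions one and two}

In this case no cancellation is needed and we may estimate the absolute value of the symbol.

\begin{prop}\label{prop:2D}
Assume $d\in\{1,2\}$ and let $U_1,U_2$ be weights on $\R^d$, each supported in a ball of radius $\frac14$. Then we have for all unit vectors $\theta,\vartheta\in\R^N$
\[
  \|U_2^\vartheta R(z)U_1^\theta\|\les[U_1][U_2]\qquad(|\Imag z|\ge1).
\]
\end{prop}
\begin{proof}
Put $m_E(\eta):=(1+||\eta|^2-E|)^{-1}$ for $\eta\in\R^d$. We apply \eqref{eq:CS} with $M(\xi)=2(1+||\xi|^2-\Real z|)^{-1}$ and take, in each factor, the Fourier transform in the corresponding variable $x'$. It then suffices to prove for $U\in\{U_1,U_2\}$ that
\begin{equation}\label{eq:2D}
  \|Um_E(D)U\|\les\|U(1-\Delta)^{-1}U\|=[U]^2\qquad\text{uniformly in }E\in\R.
\end{equation}
For $E\le4$ this follows from $m_E\les\langle\eta\rangle^{-2}$. For $E=\lambda^2>4$ we introduce the shells
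\[
  S_j:=\{\eta:||\eta|^2-E|\le2^j\}\qquad(1\le2^j\le E/2).
\]
Outside of their union we have $||\eta|^2-E|\ge E/4$. Hence
\[
  m_E\les\langle\eta\rangle^{-2}+\sum_j2^{-j}\ind_{S_j},
\]
and it remains to consider the sum. Let $K$ be its convolution kernel. There are $O(\log\lambda)$ shells, and $S_j$ has radius comparable to $\lambda$ and thickness $O(2^j/\lambda)$. For $d=1$ this gives $|K|\les\lambda^{-1}\log\lambda\les1$. For $d=2$ and $|y|\le\frac12$ the bound $|J_0(t)|\les(1+t)^{-1/2}$ for the Bessel function gives
\[
  |K(y)|\les\frac{\log\lambda}{(1+\lambda|y|)^{1/2}}\le\frac{\log(1/|y|)+\log(1+\lambda|y|)}{(1+\lambda|y|)^{1/2}}\les\log\frac1{|y|}.
\]
In both cases $|K|$ is bounded on $\{|y|\le\frac12\}$ by a constant times the positive kernel of $(1-\Delta)^{-1}$. As $\supp U$ has diameter at most $\frac12$, this proves \eqref{eq:2D}.
\end{proof}

\section{Resolvent analysis in dimension three}

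Now let $d=3$. Parts (i),(ii) of the next result are the classical arguments of Kato \cite{Kato} and Iorio, O'Carroll \cite{IOC}. The new part is (iii), which concerns two different potentials that have a particle in common.

\begin{prop}\label{prop:3D}
Let $\theta,\vartheta\in\R^N$ be unit vectors, $c:=\theta\cdot\vartheta$ and $[U_1],[U_2]<\infty$. Then we have, uniformly in $z\in\C\sm\R$,
\begin{itemize}
\item[(i)] $\|U_2^\vartheta R(z)U_1^\theta\|\le[U_1][U_2]$ if $\theta=\vartheta$,
\item[(ii)] $\|U_2^\vartheta R(z)U_1^\theta\|\les[U_1][U_2]$ if $c=0$,
\item[(iii)] $\|U_2^\vartheta R(z)U_1^\theta\|\les|c|^{-1}[U_1]_*[U_2]$ if $c\ne0$.
\end{itemize}
\end{prop}
\begin{proof}
By complex conjugation we may assume $\Imag z>0$. We may also assume that $U_1,U_2$ are bounded. Indeed, replacing $U_i$ by $U_i\ind_{U_i\le L}$ does not increase the right hand sides, and the corresponding operators converge strongly as $L\to\infty$. Put $W_1:=U_1^\theta$ and $W_2:=U_2^\vartheta$.

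To prove (i) we take the Fourier transform in $x'$. It transforms $R(z)$ into the resolvent in $\R^3$ at the point $z-|\xi'|^2$. The modulus of its kernel is at most $(4\pi|y|)^{-1}$, which is the kernel of $(-\Delta)^{-1}$, and (i) follows.

By Kato's smoothing theorem \cite{Kato}, the same bound implies
\[
  \int_\R\|Ue^{it\Delta}f\|_2^2\,dt\les[U]^2\|f\|_2^2\qquad(f\in L^2(\R^3)).
\]
If $c=0$ we have $\Delta=\Delta_1+\Delta_2+\Delta'$, where $\Delta_1,\Delta_2$ act in $\theta\cdot x,\vartheta\cdot x$ and $\Delta'$ acts in the remaining variables. Since operators in different variables commute,
\[
  |\langle W_2e^{it\Delta}W_1f,g\rangle|\le\|W_2e^{it\Delta_2}f\|_2\|W_1e^{-it\Delta_1}g\|_2.
\]
So (ii) follows from $R(z)=i\int_0^\infty e^{itz}e^{it\Delta}\,dt$ and the Cauchy-Schwarz Inequality. We prove (iii) in three steps, using the coordinates $(y,x')$ and $(\eta,\xi')$ that belong to $\theta$.

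\medskip

\textbf{Step 1:}\; Put $M(\xi):=\Imag r_z(\xi)+|\eta|^{-2}$. We claim that for bounded $U\ge0$
\begin{equation}\label{eq:M}
  \int M|\widehat{U^\theta f}|^2\,d\xi\le2[U]^2\|f\|_2^2,\qquad\int M|\widehat{U^\vartheta f}|^2\,d\xi\le2c^{-2}[U]^2\|f\|_2^2.
\end{equation}
In both cases the contribution of $\Imag r_z$ is controlled by (i). The contribution of $|\eta|^{-2}$ to the first integral is controlled by the definition of $[U]$. For the second one we write $\eta=c\,(\vartheta\cdot\xi+\eta_0)$ with $\eta_0:=c^{-1}(\theta-c\vartheta)\cdot\xi$. Since $\theta-c\vartheta\perp\vartheta$, the vector $\eta_0$ only depends on the frequency variables orthogonal to $\vartheta\cdot\xi$. Once these are fixed, the translation by $\eta_0$ amounts to multiplying $f$ by a unimodular function. This proves \eqref{eq:M}.

\medskip

\textbf{Step 2:}\; We decompose $R(z)$ into multipliers that are dominated by $M$ and triangular truncations of such multipliers. Put $\mu:=\Real z-|\xi'|^2$ and $a:=|\eta|^2-\mu$, so that $|r_z|\le1/|a|$. For $l=1,2,3$ let $\eta^{(l)}\in\R^2$ be $\eta$ without its $l$-th entry, and define
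\[
  \chi_l:=\mu^{-1}(\mu-|\eta^{(l)}|^2)_+\ \text{ if }\mu>0,\qquad\chi_l:=0\ \text{ if }\mu\le0.
\]
Then $0\le\chi_l\le1$, and $\chi_l$ does not depend on $\eta_l$. The remainder $e:=(1-\chi_1-\chi_2-\chi_3)r_z$ satisfies
\begin{equation}\label{eq:e}
  |e|\le6|\eta|^{-2}.
\end{equation}
For $\mu\le0$ this is clear from $a\ge|\eta|^2$. For $\mu>0$ we have $\mu\chi_l=(\eta_l^2-a)_+$ and hence $|\mu\chi_l-\eta_l^2|\le|a|$. Summing over $l$ gives $\mu|1-\sum_l\chi_l|\le4|a|$. So $\mu|e|\le4$ and $|a||e|\le2$, and \eqref{eq:e} follows from $|\eta|^2\le\mu+|a|$. By \eqref{eq:CS} and \eqref{eq:M}, the operator $W_2e(D)W_1$ satisfies the bound in (iii).

Now fix $l$ and let $\omega$ be the square root of $z-|\xi'|^2-|\eta^{(l)}|^2$ with positive real and imaginary parts. Then $r_z=(\eta_l^2-\omega^2)^{-1}$. After taking the Fourier transform in all variables except $y_l$, the operator $(\chi_lr_z)(D)$ becomes the convolution with $\frac{i\chi_l}{2\omega}e^{i\omega|s|}$. For $\pm s>0$ this kernel agrees with
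\[
  k_\pm(s):=\frac{i\chi_l}{2\omega}e^{\pm is\Real\omega-|s|\Imag\omega}\qquad(s\in\R),
\]
and the convolution with $k_\pm$ has the symbol
\[
  m_\pm=\frac{i\chi_l\Imag\omega}{\omega\,|\eta_l\mp\omega|^2}.
\]
We claim
\begin{equation}\label{eq:mpm}
  |m_\pm|\le8M.
\end{equation}
We may assume $\chi_l>0$. Then $\Real(\omega^2)=\mu\chi_l>0$ and thus $\Real\omega\ge|\omega|/\sqrt2$. If $|\eta_l|\le2|\omega|$, the identity $\Imag r_z=2\Real\omega\Imag\omega\,|\eta_l^2-\omega^2|^{-2}$ gives
\[
  |m_\pm|\le\frac{|\eta_l\pm\omega|^2}{2|\omega|\Real\omega}\Imag r_z\le7\Imag r_z.
\]
If $|\eta_l|>2|\omega|$, then $|m_\pm|\le4\chi_l\eta_l^{-2}$ and $|\eta|^2\chi_l\le(\eta_l^2+\mu)\chi_l\le2\eta_l^2$. This proves \eqref{eq:mpm}.

\medskip

\textbf{Step 3:}\; Let $f,g$ have compact support and $\|f\|_2=\|g\|_2=1$. We regard $F:=W_1f$ and $G:=W_2g$ as functions of $y_l$ with values in $L^2(\R^{3N-1})$, where $k_\pm(s)$ acts as a Fourier multiplier. It remains to estimate
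\[
  \mathcal I:=\iint_{s>t}\langle k_+(s-t)F(t),G(s)\rangle\,dt\,ds;
\]
the integral with $k_-$ over $\{s<t\}$ is treated in the same way. The integral converges absolutely because $|k_+|\le(\Imag z)^{-1/2}$. The measure on $\R$ with the positive density
\[
  \|f(s)\|_2^2+\|g(s)\|_2^2+\pi^{-1}(1+s^2)^{-1}
\]
has total mass $3$. Let $\mathcal D_j$ be the partition of $\R$ into $2^j$ intervals of equal mass. Up to a null set, $\{s>t\}$ is the disjoint union over $j\ge1$ of the rectangles $J\times I$, where $I,J\in\mathcal D_j$ are the left and right halves of a member of $\mathcal D_{j-1}$. By \eqref{eq:CS}, \eqref{eq:M} and \eqref{eq:mpm}, the contribution of such a rectangle is
\[
  |\langle m_+(D)\ind_IF,\ind_JG\rangle|\les|c|^{-1}[\ind_IU_1][U_2]\,\|\ind_If\|_2\|\ind_Jg\|_2\les|c|^{-1}2^{-j}[\ind_IU_1][U_2].
\]
Here $\ind_I$ stands for $\ind_I(y_l)$. Put $T:=T_{U_1}$. Then $[\ind_IU_1]^2$ is the supremum of $\langle TT^*\varphi_I,\varphi_I\rangle$ over all unit vectors $\varphi_I$ supported in $\{y_l\in I\}$. Such vectors are orthogonal for different $I\in\mathcal D_j$, so Ky Fan's maximum principle gives
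\[
  \sum_{I\in\mathcal D_j}[\ind_IU_1]^2\le\sum_{k=1}^{2^j}s_k(T)^2\le\sum_{i=0}^j2^is_{2^i}(T)^2.
\]
Using the Cauchy-Schwarz Inequality in $I$ we conclude
\[
  |\mathcal I|\les|c|^{-1}[U_2]\sum_{j\ge1}\sum_{i=0}^j2^{(i-j)/2}s_{2^i}(T)\les|c|^{-1}[U_2][U_1]_*.\qedhere
\]
\end{proof}

\section{Carleman estimates}

In this section $W$ is an arbitrary $\eps$-weight on $\R^n$, $n\ge2$. We begin with linear Carleman weights. For $k\in\R^n$ the operator $P_k:=e^{k\cdot x}(-\Delta)e^{-k\cdot x}$ has the symbol $a+ib$, where
\[
  a(\xi):=|\xi|^2-|k|^2,\qquad b(\xi):=2k\cdot\xi.
\]

\begin{lem}\label{lem:linear}
Assume $1\le\kappa\le|k|^2$ and let $G$ be the Fourier multiplier with symbol $(a+ib+i\kappa\sign b)^{-1}$. Then $\|WGW\|\le2\eps$ and
\[
  \|GWf\|_2+|k|^{-1}\|\nabla GWf\|_2\les(\eps/\kappa)^{1/2}\|f\|_2.
\]
\end{lem}
\begin{proof}
The function $t\mapsto(a+tb+i\kappa)^{-1}$ is bounded and holomorphic in the half-plane $b\Imag t>0$. So Poisson's formula gives
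\[
  g:=\frac1{a+i|b|+i\kappa}=\frac1\pi\int_\R\frac1{a+tb+i\kappa}\,\frac{dt}{1+t^2}.
\]
We have $a+tb=|\xi+tk|^2-(1+t^2)|k|^2$. Hence the multiplier $(a+tb+i\kappa)^{-1}$ is a resolvent $R(z)$ with $\Imag z=-\kappa$, conjugated by the unimodular function $e^{itk\cdot x}$. This function commutes with $W$, so (A2) implies $\|Wg(D)W\|\le\eps$. The same bound follows for $\Real g$ and for $|\Imag g|=-\Imag g$. The symbol of $G$ is $\Real g+i\sign(b)\Imag g$, so \eqref{eq:CS} yields $\|WGW\|\le2\eps$. The second claim follows from this bound for $|\Imag g|$, from (A1) and from
\[
  \kappa|g|^2\le|\Imag g|,\qquad|\xi|^2|g|^2\les|k|^2|g|^2+\langle\xi\rangle^{-2},\qquad|k|^{-2}\le\kappa^{-1}.\qedhere
\]
\end{proof}

Next we fix $\delta\in(0,1]$ and define, for large $\tau$ and $0<|x|\le1$,
\[
  \Phi:=\frac\tau\delta|x|^{-\delta},\qquad\lambda:=|\nabla\Phi|=\tau|x|^{-1-\delta},\qquad\ell:=\Big(\frac{|x|}\lambda\Big)^{1/2},\qquad\kappa:=\frac\lambda\ell.
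\]
Then $|D^2\Phi|\les\ell^{-2}$, $\ell\le\tau^{-1/2}|x|$, $\lambda\ell\ge1$ and $1\le\kappa\le\lambda^2$. We put
\begin{align*}
  P&:=e^\Phi(-\Delta)e^{-\Phi}=-\Delta-\lambda^2+2\nabla\Phi\cdot\nabla+\Delta\Phi,\\
  |u|_*&:=\kappa^{1/2}(|u|+\lambda^{-1}|\nabla u|).
\end{align*}
In the rest of this section all constants depend only on $n$ and $\delta$. The following $L^2$-estimate is standard, but we include the short proof.

\begin{lem}\label{lem:L2}
For $\tau\ge\tau_0(n,\delta)$ and all $u\in H^2(\R^n)$ with compact support in $B_1\sm\{0\}$ we have $\||u|_*\|_2\les\|\kappa^{-1/2}Pu\|_2$.
\end{lem}
\begin{proof}
The symmetric part of $P$ is $S=-\Delta-\lambda^2$. Computing its commutator with the skew-symmetric part we get
\[
  \|Pu\|_2^2\ge\|Su\|_2^2+\int4D^2\Phi(\nabla u,\nabla\bar u)+\big(4D^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)|u|^2\,dx.
\]
The Hessian $D^2\Phi$ has the eigenvalue $(1+\delta)\ell^{-2}$ in the radial direction and $-\ell^{-2}$ in the others. Put $X:=\|\ell^{-1}\nabla u\|_2^2$ and $Y:=\|\kappa u\|_2^2$. Since $\lambda|x|\ge\tau$, we obtain
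\[
  \|Pu\|_2^2\ge\|Su\|_2^2-(4+2\delta)(X-Y)+2\delta(X+Y)-C\tau^{-2}Y.
\]
Integration by parts gives $X-Y=\Real\langle Su,\ell^{-2}u\rangle+O(\tau^{-2}Y)$, and we have $\|\ell^{-2}u\|_2^2\le\tau^{-1}Y$. So $X+Y\les\|Pu\|_2^2$ for large $\tau$. We apply this to $\kappa^{-1/2}u$. As $\kappa$ is a multiple of a power of $|x|$, the commutator satisfies $|[P,\kappa^{-1/2}]u|\les\ell|x|^{-1}|u|_*\le\tau^{-1/2}|u|_*$. It can therefore be absorbed, and so can the term in $X$ where the gradient falls on $\kappa^{-1/2}$.
\end{proof}

\begin{prop}\label{prop:Carleman}
Let $\tau\ge\tau_0(n,\delta)$ and let $u\in H^1(\R^n)$ have compact support in $B_{1/2}\sm\{0\}$. If $Pu=Wf+h$ with $f,h\in L^2(B_1)$, then
\[
  \eps^{-1/2}\|Wu\|_2+\||u|_*\|_2\les\eps^{1/2}\|f\|_2+\|\kappa^{-1/2}h\|_2.
\]
\end{prop}
\begin{proof}
We may assume that $f,h$ vanish outside of $\supp u$. Since $|\nabla\ell|\les\tau^{-1/2}$, the function $\ell$ is slowly varying. So there are points $x_j$ and balls $Q_j:=B_{2\ell(x_j)}(x_j)$ with closures in $B_1\sm\{0\}$ that form a locally finite family of bounded overlap, as well as $\chi_j,\tilde\chi_j\in C_0^\infty(Q_j)$ such that
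\[
  \sum_j\chi_j=1\text{ on }B_{3/4}\sm\{0\},\quad\tilde\chi_j\chi_j=\chi_j,\quad|\partial^\alpha\chi_j|+|\partial^\alpha\tilde\chi_j|\les\ell(x_j)^{-|\alpha|}
\]
for $|\alpha|\le2$. Put $k_j:=\nabla\Phi(x_j)$, $\kappa_j:=\kappa(x_j)$ and $P_j:=P_{k_j}$. On $Q_j$ the functions $\lambda,\ell,\kappa$ are comparable to their values at $x_j$, and $|\nabla\Phi-k_j|\les\ell^{-1}$. Hence we have for $\chi\in\{\chi_j,\tilde\chi_j\}$ and all $g\in H^1$
\begin{equation}\label{eq:freeze}
  |(P-P_j)(\chi g)|+|[P_j,\chi]g|\les\kappa_j\big(|g|+|k_j|^{-1}|\nabla g|\big)\ind_{Q_j}.
\end{equation}

We first remove the singular source $Wf$. Let $G_j$ be the operator from Lemma~\ref{lem:linear} for $(k_j,\kappa_j)$ and set
\[
  g_j:=G_j(W\chi_jf),\qquad u_1:=\sum_j\tilde\chi_jg_j.
\]
The sum is finite, and $u_1\in H^1$ has compact support in $B_{3/4}\sm\{0\}$. By definition of $G_j$ we have $\|P_jg_j-W\chi_jf\|_2=\kappa_j\|g_j\|_2$. So Lemma~\ref{lem:linear}, \eqref{eq:freeze} and the bounded overlap show that $h_1:=Pu_1-Wf$ satisfies
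\begin{equation}\label{eq:u1}
  \eps^{-1/2}\|Wu_1\|_2+\||u_1|_*\|_2+\|\kappa^{-1/2}h_1\|_2\les\eps^{1/2}\|f\|_2.
\end{equation}
The remainder $u_2:=u-u_1$ solves $Pu_2=h-h_1\in L^2$, so it belongs to $H^2$. We apply Lemma~\ref{lem:GN} to $\chi_ju_2$ with $E=|k_j|^2$. Using $|a|\le|a+ib|$, \eqref{eq:freeze} and Lemma~\ref{lem:L2} we get
\begin{align*}
  \eps^{-1}\|Wu_2\|_2^2&\les\sum_j\big(\kappa_j^{-1}\|P_j(\chi_ju_2)\|_2^2+\kappa_j\|\chi_ju_2\|_2^2\big)\\
  &\les\|\kappa^{-1/2}Pu_2\|_2^2+\||u_2|_*\|_2^2\les\|\kappa^{-1/2}(h-h_1)\|_2^2.
\end{align*}
Together with \eqref{eq:u1} this proves the claim.
\end{proof}

\section{Unique continuation, Proofs of Theorem~\ref{thm:3D} and Theorem~\ref{thm:2D}}

Let $n\ge2$, let $\Omega\subset\R^n$ be open and connected, and let $0\le V\in L^1_{loc}(\Omega)$ satisfy (A1),(A2) in the sense explained in the Introduction. We consider functions $u\in H^1_{loc}(\Omega;\C^q)$ with $\Delta u\in L^1_{loc}$ and
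\begin{equation}\label{eq:ineq}
  |\Delta u|\le V|u|\quad\text{almost everywhere in }\Omega.
\end{equation}
Our linear estimates apply componentwise. By (A1) we have $V^{1/2}u\in L^2_{loc}$. If $\chi$ is a real cut-off function supported in a ball where (A1) holds with $\eps=\frac12$, then
\[
  \|\nabla(\chi u)\|_2^2\le\|u\nabla\chi\|_2^2+\int V|\chi u|^2\,dx\le\|u\nabla\chi\|_2^2+\tfrac12\|\chi u\|_{H^1}^2.
\]
This gives the Caccioppoli Inequality
\begin{equation}\label{eq:Cacc}
  \|\nabla u\|_{L^2(B_r(x_0))}\les r^{-1}\|u\|_{L^2(B_{2r}(x_0))}\qquad\text{for small }r>0.
\end{equation}
We say that $u$ vanishes to infinite order at $x_0$ if $\|u\|_{L^2(B_r(x_0))}=O(r^m)$ as $r\to0$ for all $m$. This is not enough for the weight $e^\Phi$. The next result closes the gap at points where $V$ is not too concentrated.

\begin{prop}\label{prop:upgrade}
Assume that $u$ satisfies \eqref{eq:ineq} and vanishes to infinite order at $x_0\in\Omega$, and that
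\begin{equation}\label{eq:generic}
  \int_{B_r(x_0)}V\,dx=O(r^{n-2+\gamma})\quad\text{as }r\to0\text{ for some }\gamma\in(0,2].
\end{equation}
Then $\|u\|_{L^2(B_r(x_0))}=O(\exp(-r^{-2\delta}))$ as $r\to0$, where $\delta:=\gamma/(10n)$.
\end{prop}
\begin{proof}
Let $x_0=0$ and let $r>0$ be small. We use the coordinates $x=e^{-t}\omega$ on the cylinder $Z:=\R\times S^{n-1}$, so that $dt\,d\omega=|x|^{-n}dx$. The operator $\Lambda:=(-\Delta_{S^{n-1}}+(n-2)^2/4)^{1/2}$ has the spectrum $\frac{n-2}2+\N_0$. Choose $\tau\in\frac{n-1}2+\N$ with $|\tau-r^{-\gamma/(4n)}|\le1$. The operator $L:=\Lambda^2-(\partial_t-\tau)^2$ satisfies
\[
  L\big(|x|^{-\tau+\frac{n-2}2}\varphi\big)=-|x|^{-\tau+\frac{n+2}2}\Delta\varphi.
\]
If $\sigma$ is dual to $t$, the symbol of $L$ is $p=(\Lambda-\tau+i\sigma)(\Lambda+\tau-i\sigma)$, so $|p|\ge\tau/2\ge1$. We equip $H^1(Z)$ with the equivalent norm $\|\psi\|_X:=\||p|^{1/2}\psi\|_2$. Then $\|\psi\|_X=\|L\psi\|_{X^*}$ for the dual norm.

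Put $\tilde V:=|x|^2V\ind_{B_{2r}}$. We claim that for small $r$
\begin{equation}\label{eq:cyl}
  \int_Z\tilde V|\psi|^2\le\tfrac12\|\psi\|_X^2\qquad(\psi\in H^1(Z)).
\end{equation}
Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is the spectral projection of $\psi$ onto $\{\Lambda^2+\sigma^2\le4\tau^2\}$. For the remaining large frequencies we have $|p|\ge\frac12(\Lambda^2+\sigma^2)$. So (A1), applied to $|x|^{-(n-2)/2}\psi_2$ times a fixed cut-off function, gives
\[
  \int_Z\tilde V|\psi_2|^2\le o(1)\|\psi_2\|_{H^1(Z)}^2\le o(1)\|\psi\|_X^2\qquad\text{as }r\to0.
\]
By \eqref{eq:generic}, the integral of $\tilde V$ over $Z_j:=[j,j+1]\times S^{n-1}$ is $O(r^\gamma)$ uniformly in $j$. Sobolev's Embedding Theorem then yields
\[
  \int_Z\tilde V|\psi_1|^2\les r^\gamma\sum_j\|\psi_1\|_{L^\infty(Z_j)}^2\les r^\gamma\|\psi_1\|_{H^n(Z)}^2\les r^\gamma\tau^{2n}\|\psi\|_2^2\les r^{\gamma/2}\|\psi\|_X^2.
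\]
This proves \eqref{eq:cyl}.

Now let $\chi\in C_0^\infty(B_{2r})$ be a standard cut-off function with $\chi=1$ on $B_r$, and set $\psi:=|x|^{-\tau+(n-2)/2}\chi u$. Then $\psi\in H^1(Z)$ by \eqref{eq:Cacc} and the vanishing assumption. Moreover,
\[
  |L\psi|\le\tilde V|\psi|+|x|^{-\tau+\frac{n+2}2}|[\Delta,\chi]u|.
\]
By \eqref{eq:cyl} the first term contributes at most $\frac12\|\psi\|_X$ to $\|L\psi\|_{X^*}$. Absorbing it and using \eqref{eq:Cacc} once more, we arrive at
\[
  (r/2)^{-\tau-1}\|u\|_{L^2(B_{r/2})}\le\|\psi\|_X\le2\big\||x|^{1-\tau}[\Delta,\chi]u\big\|_{L^2(\R^n)}\les r^{-\tau-1}\|u\|_{L^2(B_{4r})}.
\]
So $\|u\|_{L^2(B_{r/2})}\les2^{-\tau}$, and the claim follows from $2\delta<\gamma/(4n)$.
\end{proof}

\begin{thm}\label{thm:general}
Assume (A1),(A2) and let $u$ satisfy \eqref{eq:ineq}. Then $u=0$ in $\Omega$ provided that
\begin{itemize}
\item[(i)] $u$ vanishes to infinite order at a point $x_0$ that satisfies \eqref{eq:generic}, or
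\item[(ii)] $u$ vanishes on a set of positive measure.
\end{itemize}
\end{thm}
\begin{proof}
Assume (i). Take $\delta$ from Proposition~\ref{prop:upgrade} and put $\eps:=1/(2C)$, where $C$ is the constant from Proposition~\ref{prop:Carleman}. We first prove a local statement. Let $B\subset\Omega$ be a ball such that $W=\ind_BV^{1/2}$ is an $\eps$-weight, and let $B_{4R}(x_*)\subset B$ with $R\le\frac18$. Then
\begin{equation}\label{eq:local}
  \|u\|_{L^2(B_r(x_*))}=O(\exp(-r^{-2\delta}))\quad\Longrightarrow\quad u=0\text{ in }B_R(x_*).
\end{equation}
To see this let $x_*=0$. Choose $\chi\in C_0^\infty(B_{3R})$ with $\chi=1$ on $B_{2R}$, and a standard cut-off function $\zeta_\rho$ that vanishes on $B_\rho$ and equals $1$ outside of $B_{2\rho}$. The function $u_\rho:=e^\Phi\chi\zeta_\rho u$ solves $Pu_\rho=Wf+h$ with $|f|\le W|u_\rho|$ and $h=-e^\Phi[\Delta,\chi\zeta_\rho]u$. By the choice of $\eps$, the term involving $f$ in Proposition~\ref{prop:Carleman} can be absorbed. Since $\kappa\ge1$, we get $\|u_\rho\|_2\les\|h\|_2$. For fixed $\tau$, \eqref{eq:Cacc} and the decay assumption give
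\[
  \|h\|_{L^2(B_{2\rho})}\les\rho^{-2}\exp(\tau\delta^{-1}\rho^{-\delta})\|u\|_{L^2(B_{4\rho})}\to0\qquad\text{as }\rho\to0.
\]
It follows that
\[
  \exp(\tau\delta^{-1}R^{-\delta})\|u\|_{L^2(B_R)}\les\exp(\tau\delta^{-1}(2R)^{-\delta})\|[\Delta,\chi]u\|_2,
\]
and letting $\tau\to\infty$ proves \eqref{eq:local}.

By Proposition~\ref{prop:upgrade} and \eqref{eq:local}, the largest open set $O\subset\Omega$ on which $u$ vanishes is nonempty. Let $x_1\in\Omega$ belong to its closure and choose a ball $B=B_{5R}(x_1)$ as above. Applying \eqref{eq:local} to a point $x_*\in O\cap B_R(x_1)$ shows $x_1\in O$. Since $\Omega$ is connected, we conclude $O=\Omega$.

We reduce (ii) to (i) by the argument of de Figueiredo, Gossez \cite{FG}. By Lebesgue's Differentiation Theorem there is a density point $x_0$ of $\{u=0\}$ that satisfies \eqref{eq:generic} with $\gamma=2$, say $x_0=0$. Fix $p>2$ with $H^1(B_1)\subset L^p(B_1)$. The inequalities of H\"older and Sobolev, together with \eqref{eq:Cacc}, give
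\begin{align*}
  \|u\|_{L^2(B_r)}&\les\Big(\frac{|B_r\cap\{u\ne0\}|}{r^n}\Big)^{\frac12-\frac1p}\big(\|u\|_{L^2(B_r)}+r\|\nabla u\|_{L^2(B_r)}\big)\\
  &\le o(1)\|u\|_{L^2(B_{2r})}\qquad\text{as }r\to0.
\end{align*}
Iterating this inequality shows that $u$ vanishes to infinite order at $x_0$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:3D} and Theorem~\ref{thm:2D}:}
If $dN=1$ the claim is the uniqueness theorem for linear ordinary differential equations, so let $n:=dN\ge2$. Replacing $v$ by $v-E/N$ we may assume $E=0$. Then $\Psi$ satisfies \eqref{eq:ineq} with
\[
  V(x):=\sum_i|v(x_i)|+\sum_{i<j}|w(x_i-x_j)|,
\]
and by Theorem~\ref{thm:general} we only have to check (A1),(A2). Let $\Theta\subset\R^N$ consist of the unit vectors $e_i$ and $(e_i-e_j)/\sqrt2$, $i<j$. Given $x_0\in\Omega$ and $0<\rho\le\frac14$, we define
\[
  U_\theta(y):=\ind_{B_\rho(\theta\cdot x_0)}(y)\cdot\begin{cases}|v(y)|^{1/2}&\text{if }\theta=e_i,\\|w(\sqrt2y)|^{1/2}&\text{if }\theta=(e_i-e_j)/\sqrt2,\end{cases}
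\]
and $W_\theta:=(U_\theta)^\theta$. Then $W:=\ind_{B_\rho(x_0)}V^{1/2}$ is the product of $\sum_\theta W_\theta$ and a function with values in $[0,1]$. Hence
\[
  \|W\varphi\|_2\le\sum_{\theta\in\Theta}[U_\theta]\|\varphi\|_{H^1},\qquad\|WR(z)W\|\le\sum_{\theta,\vartheta\in\Theta}\|W_\vartheta R(z)W_\theta\|.
\]
Lemma~\ref{lem:small} gives $[U_\theta]\to0$ as $\rho\to0$, which proves (A1). For $d\le2$, Proposition~\ref{prop:2D} then proves (A2).

For $d=3$, the terms with $\theta=\vartheta$ or $\theta\perp\vartheta$ tend to zero uniformly in $z$ by Proposition~\ref{prop:3D}~(i),(ii). This includes all terms that involve only $v$. In each of the remaining terms we have $|\theta\cdot\vartheta|\ge\frac12$, and at least one of the two vectors belongs to a pair of particles. Taking adjoints, we may assume that it is $\theta$. Then $[U_\theta]_*\to0$ by Lemma~\ref{lem:small}, because the dilation by $\sqrt2$ multiplies all singular values by the same constant. So Proposition~\ref{prop:3D}~(iii) completes the proof of (A2). \qed

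\section{The Hohenberg-Kohn Theorem}

Let $v,w$ be real, let $w$ be even, and assume that \eqref{eq:form} holds with $\R^d$ in place of $B$. Then $H(v,w)$ is defined by its quadratic form on the symmetric or antisymmetric $H^1$-functions, with or without spin. We write $\rho_\Psi$ for the one-particle density of $\Psi$. The argument of Hohenberg, Kohn and Lieb \cite{HK,Lieb} now applies to all infinitesimally form-bounded external potentials.

\begin{cor}\label{cor:HK}
Assume $d\le3$ and that $(v_1,w)$ and $(v_2,w)$ are as above. If $d=3$ assume \eqref{eq:Mac}. If $H(v_1,w)$ and $H(v_2,w)$ have normalized ground states $\Psi_1,\Psi_2$ in the same symmetry class with $\rho_{\Psi_1}=\rho_{\Psi_2}$, then $v_1-v_2$ is constant.
\end{cor}
\begin{proof}
Let $E_1,E_2$ be the ground state energies and put $J:=\int(v_1-v_2)\rho_{\Psi_1}\,dy$, which is finite by the form bound. Using each ground state as a trial state for the other operator we get $E_1\le E_2+J$ and $E_2\le E_1-J$. So equality holds, and $\Psi_2$ is also a ground state of $H(v_1,w)$. Subtracting the two equations for $\Psi_2$ gives
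\[
  \Big(\sum_{i=1}^N(v_1-v_2)(x_i)-E_1+E_2\Big)\Psi_2=0.
\]
Theorems~\ref{thm:3D} and~\ref{thm:2D}, whose proofs cover vector-valued functions, show $\Psi_2\ne0$ almost everywhere. So the bracket vanishes almost everywhere, and integrating it over $x_2,\ldots,x_N\in B_1$ proves the claim.
\end{proof}

Condition \eqref{eq:Mac} enters our proofs only through Proposition~\ref{prop:3D}~(iii). We do not know whether $[U_1]_*$ can be replaced by $[U_1]$ in that estimate. If so, Theorem~\ref{thm:general} would give the conjecture of Lewin, Lieb and Seiringer for $d=3$ without any extra assumption.

\end{document}
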